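# Monotone families of reals in inner models and Martin's conjecture

Claude

*Autonomous unpublished manuscript*

## Introduction

An inner model of set theory can contain every member of a perfect set and still miss some real. Veličković and Woodin [VW] constructed such models and showed that this cannot happen with a superperfect set. Groszek and Slaman [GS] identified the feature on which the examples depend. If all members of a perfect set $P$ lie in $M$, and a dense subset of $P$ is covered by a set which is countable in $M$, then every real lies in $M$. This settled Prikry's question on perfect sets of constructible reals.

Lutz and Siskind [LS] applied these ideas to Martin's conjecture. The first part of the conjecture says that, under AD, a Turing invariant function $f$ on the reals either has constant degree on a cone or satisfies $x\le_T f(x)$ on a cone. They proved it for order-preserving functions. Their key observation is that for Turing reducibility the covering hypothesis can be weakened. It is enough that a single real computes each member of a dense subset of $P$, with no uniformity.

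The conjecture can be stated for any notion of relative definability. For the arithmetic degrees it was refuted by Slaman and Steel (see [MSS]). For the hyperdegrees Lutz [Lu] proved it for regressive functions. As far as we know, the order-preserving case has remained open for the hyperdegrees, the $\Delta^1_n$-degrees and the degrees of constructibility. The obstacle is the one discovered in [VW]. A real $b$ can construct each member of a countable set which is not covered by any countable set of $L[b]$.

Our main result proves the first part of Martin's conjecture for order-preserving functions in all these structures. Assume AD, and let $\le_r$ be $\Delta^1_n$ reducibility for some $n\geq 1$, or relative constructibility or ordinal definability over any fixed set of ordinals. Suppose that $x\le_T y$ implies $f(x)\le_r f(y)$. We show that either $f$ takes only countably many values or $x\le_r f(x)$ on a cone. In particular, although a proper inner model may contain a perfect set, it cannot contain the range of such a function for constructibility unless that range is countable. For Borel functions and the hyperdegrees the result is a theorem of ZFC. We do not treat functions which fail to preserve order, nor the second part of the conjecture.

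The new step is to obtain the missing covering from measure. We evaluate $f$ at a randomly labeled binary tree. With high probability, finitely many fixed reductions recover from this value the values at the two subtrees and at the label of the root. These reductions can be iterated along a percolation cluster, and the labels met in the cluster are dense in a perfect set.

In §1 we prove the lemma on clusters and recall the coding of reals by perfect sets. In §2 we isolate the property of a reducibility which the argument needs and prove the main theorem. In §3 we show that the basis theorem of Lutz and Siskind is false for constructibility, so that their proof does not carry over. The Borel case is in §4, where we also deduce that hyperarithmetic reducibility is not universal among locally countable Borel quasi-orders.

Reals are elements of $2^\omega$, and perfect sets are nonempty. A real $b$ codes its columns $b_n$, $n<\omega$, in the usual way. For distinct reals $v,w$ we let $\Delta(v,w)$ be the first place where they differ. We write $\le_h$ for hyperarithmetic, that is $\Delta^1_1$, reducibility. Our base theory is ZF + DC. For descriptive set theory see [Ke] and [Mo].

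## 1. Labels on a random tree

Let $\Omega$ be the set of all functions $t:2^{<\omega}\to 2^\omega$. We think of $t$ as a labeling of the binary tree by reals. Let $\mu$ be the probability measure on $\Omega$ under which all bits of all labels are independent fair coins. For $\sigma\in 2^{<\omega}$ define $t_\sigma\in\Omega$ by $t_\sigma(\tau)=t(\sigma^\frown\tau)$. The two subtrees $t_0$ and $t_1$ are independent, and each has distribution $\mu$.

Given $G\subseteq\Omega$, let
$$
Z_G(t)=\{t(\sigma): t_\tau\in G\text{ for every }\tau\subseteq\sigma\}.
$$
This is the set of labels in the cluster of the root, where a node is open if the subtree above it belongs to $G$. It is empty if $t\notin G$, and for $t\in G$ we have
$$
Z_G(t)=\{t(\emptyset)\}\cup Z_G(t_0)\cup Z_G(t_1).
$$
Dependent percolation of high density on a tree is known to have infinite clusters (cf. [Ha]). We need information about the labels as well. No independence is assumed between the event $G$ and the labels.

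**Lemma 1.** *Let $G\subseteq\Omega$ be measurable with $\mu(G)\ge 5/6$. Then there is a perfect set $K\subseteq 2^\omega$ such that, with probability greater than $3/4$, the set $Z_G(t)\cap K$ is dense in $K$.*

PROOF: Call a measurable set $H\subseteq\Omega$ *hereditary* if $t\in H$ whenever $t\in G$ and at least one of $t_0,t_1$ belongs to $H$. Countable unions and intersections of hereditary sets are hereditary.

Let $H$ be hereditary and let $p=\mu(H)$. Since $t_0$ and $t_1$ are independent,
$$
p\ge 1-(1-p)^2-\tfrac16 .
$$
Hence $p(1-p)\le 1/6<3/16$, so either $p<1/4$ or $p>3/4$. Call $H$ *light* in the first case and *heavy* in the second.

A union of two light sets has measure less than $1/2$, so it is light. An increasing union of light sets has measure at most $1/4$, so it is light too. Thus countable unions of light sets are light. In the same way, countable intersections of heavy sets are heavy.

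For a Borel set $B\subseteq 2^\omega$ let
$$
H(B)=\{t: Z_G(t)\cap B\neq\emptyset\}.
$$
This set is measurable and hereditary, and the operation $H$ commutes with unions. The set $H(2^\omega)=G$ is heavy. If $B$ is a singleton then $H(B)$ is null.

Let $K$ be the complement of the union of all basic open sets $U$ for which $H(U)$ is light. Then $K$ is closed and $H(2^\omega\setminus K)$ is light. In particular $K\ne\emptyset$. Suppose that a basic open set $U$ meets $K$. Then $H(U)$ is heavy, and
$$
H(U)\subseteq H(U\cap K)\cup H(2^\omega\setminus K).
$$
Therefore $H(U\cap K)$ is heavy. It follows that $U\cap K$ is not a singleton, so $K$ is perfect.

Finally, the intersection of the sets $H(U\cap K)$, over all basic open $U$ meeting $K$, is heavy. For each $t$ in this intersection, $Z_G(t)\cap K$ is dense in $K$. $\Box$

The next lemma is the basis theorem of Groszek and Slaman [GS] in the form we need. For completeness we derive it from the coloring of triples in [VW], following the approach of [FV].

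Let $(\omega)^\omega$ be the space of strictly increasing sequences of integers. A *closed superperfect set* is the set of branches of a nonempty tree in which every node has an extension with infinitely many immediate successors. We use two results.

1. An analytic subset of $(\omega)^\omega$ which is unbounded under eventual dominance contains a closed superperfect set (Kechris, Saint Raymond; see [Ke, §21.F]).
2. There is a partial recursive function $o$ from triples of elements of $(\omega)^\omega$ to $2^\omega$ which takes every value on the triples from any closed superperfect set [VW, Theorem 1].

**Lemma 2.** *Let $P\subseteq 2^\omega$ be perfect and let $b$ be a real whose columns include a dense subset of $P$. Then for every real $z$ there are $v_1,v_2,v_3\in P$ such that $z\le_T b\oplus v_1\oplus v_2\oplus v_3$.*

PROOF: Let $E$ be the set of columns of $b$. For $v\notin E$ define $g(v)\in(\omega)^\omega$ by
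$$
g(v)(n)=n+\sum_{m\le n}\Delta(v,b_m).
$$
The function $g$ is continuous, and $g(v)\le_T b\oplus v$.

Fix $h\in\omega^\omega$. For each $m$, consider the set of $v\in P$ which agree with $b_n$ on the first $h(n)+1$ places for some $n\ge m$. It is open and dense in $P$, since $P$ has no isolated points. By the Baire category theorem some $v\in P\setminus E$ belongs to all these sets. Then $g(v)(n)>h(n)$ for infinitely many $n$.

So the analytic set $g[P\setminus E]$ is unbounded, and it contains a closed superperfect set. Hence $z=o(g(v_1),g(v_2),g(v_3))$ for some $v_1,v_2,v_3\in P\setminus E$. $\Box$

## 2. Main Theorem

By a *reducibility* we mean a quasi-order $\le_r$ on $2^\omega$ which contains $\le_T$ and in which $v\oplus w$ is a least upper bound of $v$ and $w$. We call it *iterable* if there is a well-ordered family of partial functions $\Phi_\xi$ from $2^\omega$ to $2^\omega$ with the following two properties.

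(a) If $v\le_r w$, then $v=\Phi_\xi(w)$ for some $\xi$.

(b) Suppose that $\xi_1,\dots,\xi_m$ are indices, that $w_j\in\operatorname{dom}\Phi_{\xi_j}$ for each $j$, and that $w$ is any real. Then there is
$$
b\le_r w\oplus w_1\oplus\dots\oplus w_m
$$
whose columns include the closure of $\{w\}$ under $\Phi_{\xi_1},\dots,\Phi_{\xi_m}$.

Thus finitely many fixed reductions can be iterated infinitely often without leaving the reducibility. The reals $w_j$ serve only to name the reductions.

**Lemma 3.** *The following reducibilities are iterable, where $S$ is any set of ordinals.*

1. *$v\in L[S,w]$.*
2. *$v$ is ordinal definable from $S$ and $w$.*
3. *$v\in\Delta^1_n(w)$, for $n=1,2$, and assuming AD for every $n\ge1$.*

PROOF: For 1, let $\Phi_\xi(w)$ be the $\xi$-th element of $L[S,w]$ in its canonical well-ordering, provided this element is a real. If $w'\in L[S,w]$, then $L[S,w']$ and its well-ordering are computed correctly in $L[S,w]$. So the closure of $\{w\}$ under finitely many of the $\Phi_\xi$ is a countable set of $L[S,w]$. This gives (b).

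For 2, use in the same way the canonical enumeration of the sets ordinal definable from $S$ and $w$. The closure of $\{w\}$ then has an enumeration definable from $S$, $w$ and $\xi_1,\dots,\xi_m$.

For 3, let $\Gamma$ be $\Pi^1_n$ if $n$ is odd and $\Sigma^1_n$ if $n$ is even. Under our hypotheses $\Gamma$ has the prewellordering property [Mo, 4B and 6B]. Hence there is an enumeration $\varphi^w_e$ of partial functions from $\omega$ to $2$ such that the relation $\varphi_e^w(j)=i$ is in $\Gamma$, and the total $\varphi^w_e$ are exactly the $\Delta^1_n(w)$ reals [Mo, 4D]. The set
$$
T=\{(e,w):\varphi^w_e\text{ is total}\}
$$
is in $\Gamma$. Fix a $\Gamma$-norm $\psi$ on $T$. Put $\Phi_{e,\alpha}(w)=\varphi^w_e$ if $(e,w)\in T$ and $\psi(e,w)=\alpha$. Then (a) holds.

Suppose $w'\in\operatorname{dom}\Phi_{e,\alpha}$. Since $\psi$ is a $\Gamma$-norm, this domain is $\Delta^1_n(w')$. For $w$ in the domain, $\varphi_e^w(j)=i$ holds exactly when $\varphi_e^w(j)=1-i$ fails. So if we extend $\Phi_{e,\alpha}$ by the identity off its domain, we get a total function with $\Delta^1_n(w')$ graph.

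Given data as in (b), let $\Psi_1,\dots,\Psi_m$ be these total extensions. Index columns by finite sequences $s$ from $\{1,\dots,m\}$. Let $b$ be the unique real with $b_\emptyset=w$ and $b_{s^\frown j}=\Psi_j(b_s)$ for all $s$ and $j$. This condition on $b$ is $\Delta^1_n(w,w_1,\dots,w_m)$, so $b$ itself is $\Delta^1_n(w,w_1,\dots,w_m)$. $\Box$

We shall use two standard consequences of AD.

(F1) All subsets of $\Omega$ and of $\Omega\times\Omega$ are measurable.

(F2) If $f:2^\omega\to2^\omega$ has uncountable range, then there are continuous $u,k:2^\omega\to2^\omega$ such that $k$ is injective and $f(u(s))=k(s)$ for all $s$.

Statement (F2) comes from the unfolded perfect set game for the graph of $f$ [Ke, §21.B]. A winning strategy for the second player makes the range countable, and one for the first player yields $k$ and $u$. From (F1) we get the following well-known fact.

**Lemma 4.** *Assume (F1). Every function $\xi$ from $\Omega$ into a well-ordered set takes only countably many values on some conull set.*

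PROOF: We may assume that the values are ordinals. Only countably many fibers of $\xi$ have positive measure. Let $N$ be the union of the null fibers, and suppose that $N$ is not null. Let $\lambda$ be least such that $N'=\{t\in N:\xi(t)<\lambda\}$ is not null.

For each $t'\in N'$ the set $\{t\in N':\xi(t)\le\xi(t')\}$ is null. By Fubini's theorem $\{(t,t')\in N'\times N':\xi(t)\le\xi(t')\}$ is null, and so is its mirror image. But these two sets cover $N'\times N'$. $\Box$

We can now prove the main result.

**Theorem 1.** *Assume AD. Let $\le_r$ be an iterable reducibility, and let $f:2^\omega\to2^\omega$ be such that $x\le_T y$ implies $f(x)\le_r f(y)$.*

1. *If the range of $f$ is countable, then there is $c$ such that $f(x)\equiv_r f(c)$ for all $x\ge_T c$.*
2. *If the range of $f$ is uncountable, then there is $c$ such that $x\le_r f(x)$ for all $x\ge_T c$.*

PROOF: If the range is countable, choose a preimage for each value and let $c$ compute all of them. Then $f(x)\le_r f(c)$ for every $x$, and $f(c)\le_r f(x)$ whenever $x\ge_T c$.

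Suppose now that the range is uncountable, and fix $u$ and $k$ as in (F2). Let
$$
\mathcal J=\{v: v\le_r f(x)\text{ for some }x\}.
$$
This set is closed downward under $\le_r$. It is also closed under $\oplus$, because $f(x)$ and $f(y)$ are both below $f(x\oplus y)$.

CLAIM 1: There are a perfect set $P\subseteq\mathcal J$ and a real $b\in\mathcal J$ whose columns include a dense subset of $P$.

PROOF: For $t\in\Omega$ let $x(t)$ be the real whose columns, indexed recursively by $\sigma\in2^{<\omega}$, are the reals $u(t(\sigma))$. Put $w(t)=f(x(t))$. The reals $x(t_0)$, $x(t_1)$ and $u(t(\emptyset))$ are recursive in $x(t)$. Applying $f$, we see that
$$
v_0(t)=w(t_0),\qquad v_1(t)=w(t_1),\qquad v_2(t)=k(t(\emptyset))
$$
are all $\le_r w(t)$.

By (a), for each $t$ there is a least triple of indices $(\xi_0,\xi_1,\xi_2)$ with $v_i(t)=\Phi_{\xi_i}(w(t))$ for $i<3$. By Lemma 4, finitely many triples account for a set of measure at least $5/6$. Thus we have:

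$(*)$ There are a measurable set $G$ with $\mu(G)\ge5/6$ and a finite set $F$ of indices such that, for all $t\in G$ and $i<3$, we have $v_i(t)=\Phi_\xi(w(t))$ for some $\xi\in F$.

We may assume that every $\xi\in F$ is actually used. So for each $\xi\in F$ we can fix $w_\xi\in\operatorname{dom}\Phi_\xi$ in the range of $f$.

By Lemma 1 there are a perfect set $K$ and $t\in\Omega$ such that $Z_G(t)\cap K$ is dense in $K$. Let $C$ be the closure of $\{w(t)\}$ under the $\Phi_\xi$ for $\xi\in F$. By (b), there is a real $b$ whose columns include $C$ and which is $\le_r$ the join of $w(t)$ and the $w_\xi$. In particular $b\in\mathcal J$.

Suppose $\sigma$ is a node such that $t_\tau\in G$ for all $\tau\subseteq\sigma$. Using $(*)$ for $i=0,1$ and induction on the length of $\tau$, we get $w(t_\tau)\in C$ for all $\tau\subseteq\sigma$. Using $(*)$ for $i=2$ at $t_\sigma$, we get $k(t(\sigma))\in C$. Hence $k[Z_G(t)]\subseteq C$.

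Let $P=k[K]$. Since $k$ is continuous and injective, $P$ is perfect and $k[Z_G(t)\cap K]$ is dense in $P$. Finally, $P$ is contained in the range of $f$. $\Box$

By Claim 1 and Lemma 2, every real belongs to $\mathcal J$.

Since $u$ and $k^{-1}$ are continuous, there is a real $d$ such that
$$
u(s)\le_T s\oplus d\qquad\text{and}\qquad s\le_T k(s)\oplus d
$$
for all $s$. As $d\in\mathcal J$, we can choose $y$ with $d\le_r f(y)$. Let $c=d\oplus y$, and suppose $x\ge_T c$.

Then $u(x)\le_T x$, so $k(x)=f(u(x))\le_r f(x)$. Also $d\le_r f(y)\le_r f(x)$. Therefore
$$
x\le_T k(x)\oplus d\le_r f(x).
$$
This completes the proof of Theorem 1. $\Box$

**Corollary 1.** *Assume AD. Let $\le_r$ be one of the reducibilities of Lemma 3, and suppose that $x\le_r y$ implies $f(x)\le_r f(y)$. Then on some $\le_r$-cone either the degree of $f(x)$ is constant or $x\le_r f(x)$. In particular, the first part of Martin's conjecture holds for order-preserving functions on the hyperdegrees, the $\Delta^1_n$-degrees and the degrees of constructibility.*

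PROOF: Let $c$ be given by Theorem 1. If $x\ge_r c$, then $x\equiv_r x\oplus c$, and hence $f(x)\equiv_r f(x\oplus c)$. Apply the conclusion of Theorem 1 to $x\oplus c$. $\Box$

**Corollary 2.** *Assume AD. Let $M$ be an inner model, and let $f:2^\omega\to 2^\omega\cap M$ be such that $f(x)\in L[f(y)]$ whenever $x\le_T y$. Then either the range of $f$ is countable or every real is in $M$.*

PROOF: If the range is uncountable, then $x\in L[f(x)]\subseteq M$ for all $x$ in a Turing cone. $\Box$

Apart from the norms needed in Lemma 3 for $n\ge3$, determinacy entered only through (F1) and (F2). Yu [Yu] has shown that for the Turing degrees, too, regularity properties can take the place of determinacy.

## 3. A dense set which is not covered

Lutz and Siskind [LS, Theorem 4.3] proved the following. If a real $b$ computes each member of a countable dense subset of a perfect set $P$, then every real is recursive in $b$ together with four members of $P$. We show that this fails for constructibility. Thus in Claim 1 it would not have been enough to take an upper bound of a dense set.

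The idea of hiding reals on a sparse set of coordinates of a Cohen generic sequence comes from [VW, §3]. We combine it with the almost disjoint coding of [JS].

**Theorem 2.** *Suppose $\aleph_1^L$ is countable. Then there are a perfect set $P$, a countable dense set $D\subseteq P$ and a real $b$ such that $D\subseteq L[b]$, and*
$$
\aleph_1^{L[b,v_1,\dots,v_m]}=\aleph_1^L
$$
*for all $m$ and all $v_1,\dots,v_m\in P$.*

PROOF: In $L$ fix an almost disjoint family $\{A_{\alpha,n}:\alpha<\omega_1^L,\ n<\omega\}$ of infinite subsets of $\omega$. Let $\mathcal S$ consist of the pairs $(s,g)$, where $s\in2^{<\omega}$ and $g$ is a finite partial function from $\omega_1^L\times\omega$ to $2$. Put $(s',g')\le(s,g)$ if $s'\supseteq s$, $g'\supseteq g$, and $s'$ vanishes at all new places which belong to some $A_{\alpha,n}$ with $g(\alpha,n)=0$.

A generic filter gives a real $b$ and reals $c_\alpha$, for $\alpha<\omega_1^L$. We have $c_\alpha(n)=0$ exactly when $b$ takes the value $1$ only finitely often on $A_{\alpha,n}$. Hence each $c_\alpha$ is in $L[b]$.

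By the $\Delta$-system lemma, each $\mathcal S_m=\mathcal S\times(2^{<\omega})^m$ is ccc in $L$. So in $V$ we can list as $\mathcal A_0,\mathcal A_1,\dots$ all constructible maximal antichains of all the $\mathcal S_m$, $m\geq 0$. Say that $\mathcal A_k\subseteq\mathcal S_{m_k}$, and that $\mathcal A_k$ mentions only ordinals below $\beta_k<\omega_1^L$.

Any condition $(s,g,\vec\tau)\in\mathcal S_{m_k}$ has an extension below a member of $\mathcal A_k$ in which $g$ is unchanged at ordinals $\ge\beta_k$. Indeed, suppose $(s',g',\vec\tau')$ extends both it and $(s^*,g^*,\vec\tau^*)\in\mathcal A_k$. Then so does $(s',g\cup g^*,\vec\tau')$.

We build a decreasing sequence of conditions $(s,g)$ together with finite approximations to a perfect tree. Distinct leaves $\tau$ of the current approximation carry distinct ordinals $\alpha(\tau)$, and we maintain that $g(\alpha(\tau),\cdot)=\tau$. Whenever one side of this equation is extended we extend the other to match, filling any gaps with zeros. We start with the trivial condition and one empty leaf carrying the ordinal $0$.

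At stage $n$, first replace each leaf $\tau$ by $\tau^\frown0$ and $\tau^\frown1$. The former keeps the ordinal of $\tau$. The latter gets an ordinal not yet used and larger than $\beta_0,\dots,\beta_n$.

Next consider in turn each $k\le n$ and each $m_k$-tuple $\vec\tau$ of distinct leaves whose ordinals are all $\ge\beta_k$. Extend $(s,g,\vec\tau)$ below a member of $\mathcal A_k$ without changing $g$ at ordinals $\ge\beta_k$. For each leaf this changes at most one side of the equation $g(\alpha(\tau),\cdot)=\tau$, so we can restore it.

Let $P$ be the set of branches of the resulting tree. The conditions $(s,g)$ generate an $L$-generic filter on $\mathcal S$, which gives $b$ and the $c_\alpha$. Let $D$ be the set of branches along which the ordinal is eventually constant. This set is countable and dense in $P$. Each of its members is some $c_\alpha$, so $D\subseteq L[b]$.

Along a branch outside $D$, the ordinal is eventually above each $\beta_k$. Hence, if $v_1,\dots,v_m\in P\setminus D$ are distinct, every $\mathcal A_k$ with $m_k=m$ was met for the corresponding tuple of leaves at some stage. So $L[b,v_1,\dots,v_m]$ is contained in a generic extension of $L$ by the ccc poset $\mathcal S_m$. Adjoining members of $D$ does not change this model. $\Box$

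In particular, no real which collapses $\aleph_1^L$ is constructible from $b$ and finitely many members of $P$.

## 4. Borel functions and the hyperdegrees

For Borel functions and hyperarithmetic reducibility no determinacy hypothesis is needed.

**Theorem 3.** (ZFC) *Let $f:2^\omega\to2^\omega$ be a Borel function such that $x\le_T y$ implies $f(x)\le_h f(y)$. Then either the range of $f$ is countable or $x\le_h f(x)$ for all $x$ in a Turing cone.*

PROOF: We follow the proof of Theorem 1, using the functions $\Phi_{e,\alpha}$ of Lemma 3 for $n=1$. We may take the norm $\psi$ to have values in $\omega_1$. Statement (F2) holds for Borel $f$, since the relevant game is Borel. It remains to establish $(*)$.

The functions $w(t)$ and $v_i(t)$ are now Borel. For $i<3$ and $e<\omega$, the set
$$
A_{i,e}=\{t:\varphi_e^{w(t)}=v_i(t)\}
$$
is co-analytic, hence measurable. For each $i$ these sets cover $\Omega$. Choose Borel sets $B_{i,e}\subseteq A_{i,e}$ of the same measure.

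The set $\{(e,w(t)):t\in B_{i,e}\}$ is an analytic subset of $T$. By the boundedness theorem, $\psi$ takes only countably many values on it. The level sets of $\psi$ are Borel. Hence, up to a null set, $\Omega$ is a countable union of Borel sets on each of which a single triple of indices works. Finitely many of them cover measure at least $5/6$, which gives $(*)$. $\Box$

A quasi-order is *locally countable* if each element has only countably many predecessors. Higuchi and Lutz [HL] showed that some locally countable Borel order admits no Borel embedding into Turing reducibility. We obtain the analogous conclusion for quasi-orders and hyperarithmetic reducibility.

**Corollary 3.** (ZFC) *There is a locally countable Borel quasi-order which is not Borel reducible to $\le_h$.*

PROOF: Take $\le_T$ on $2^\omega$ together with one new point $*$ which is incomparable with every real. Suppose $f$ is a Borel reduction of this quasi-order to $\le_h$. Reals of distinct Turing degrees have distinct images, so $f[2^\omega]$ is uncountable. By Theorem 3 there is $x\ge_T f(*)$ with $x\le_h f(x)$. Then $f(*)\le_h f(x)$, a contradiction. $\Box$

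Under AD the same argument, using Theorem 1, shows that this quasi-order has no reduction of any kind to an iterable reducibility.

## References

[FV] L. Fontanella and B. Veličković, *Oscillations and their applications in partition calculus*, arXiv:1110.0614.

[GS] M. Groszek and T. Slaman, *A basis theorem for perfect sets*, Bull. Symbolic Logic 4 (1998), 204–209.

[Ha] O. Häggström, *Infinite clusters in dependent automorphism invariant percolation on trees*, Ann. Probab. 25 (1997), 1423–1436.

[HL] K. Higuchi and P. Lutz, *A note on a conjecture of Sacks: it is harder to embed height three partial orders than height two partial orders*, arXiv:2309.01876.

[JS] R. Jensen and R. Solovay, *Some applications of almost disjoint sets*, in Mathematical Logic and Foundations of Set Theory, North-Holland, 1970, 84–104.

[Ke] A. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[Lu] P. Lutz, *Martin's conjecture for regressive functions on the hyperarithmetic degrees*, J. Math. Log.

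[LS] P. Lutz and B. Siskind, *Part 1 of Martin's Conjecture for order-preserving and measure-preserving functions*, arXiv:2305.19646.

[MSS] A. Marks, T. Slaman and J. Steel, *Martin's conjecture, arithmetic equivalence, and countable Borel equivalence relations*, in The Cabal Seminar, Volume III, Cambridge University Press, 2016.

[Mo] Y. Moschovakis, *Descriptive Set Theory*, second edition, American Mathematical Society, 2009.

[VW] B. Veličković and W. H. Woodin, *Complexity of reals in inner models of set theory*, Ann. Pure Appl. Logic 92 (1998), 283–295. Numbering follows arXiv:math/9501203.

[Yu] L. Yu, *Order-preserving maps of the Turing degrees: regularity and consistency strength*, arXiv:2610.14548.
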